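\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Eventual monotonicity of the mean passage time in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the passage time $T$ of i.i.d.~first-passage percolation on $\Z^d$, $d \geq 2$. A problem going back to Hammersley and Welsh asks whether $\E T(0,n\mathbf{e}_1)$ increases with $n$, at least when $n$ is large. We prove that it does for large $n$. In fact, for every $x \in \Z^d$, the increment $\E T(0,(n+1)x) - \E T(0,nx)$ converges to the time constant $\mu(x)$. We assume only that these means are finite and that the weights satisfy the condition of van den Berg and Kesten, as all continuous distributions do. On the axis of the square lattice, the result holds for every distribution with finite mean and positive time constant. Nothing is assumed about the limit shape. The main step is to show that long, nearly optimal detours pass over only a small fraction of a geodesic.
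\end{abstract}

\section{Introduction}

\subsection{Background and the model}

Hammersley and Welsh \cite{HW65} proposed first-passage percolation (FPP) in 1965, in part as a spatial form of renewal theory. Their subadditivity argument shows that the mean passage time is asymptotically linear in the distance, but gives no information about its individual increments. Those increments are the subject of this paper. General background can be found in \cite{ADH17}.

Let $d \geq 2$, and give the nearest-neighbor edges of $\Z^d$ i.i.d.~nonnegative weights $t=(t_e)$ with distribution function $F$. For a lattice path $\pi$, write $\#\pi$ for its number of edges and $T(\pi)$ for the sum of their weights. The \underline{passage time} $T(u,v)$ is the infimum of $T(\pi)$ over paths from $u$ to $v$, and a path attaining it is a \underline{geodesic}. Throughout, we assume
\begin{equation}\label{eq: basic}
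F(0) < p_c \quad \text{and} \quad \E Y < \infty,
\end{equation}
where $p_c$ is the bond percolation threshold and $Y$ is the minimum of $2d$ independent weights. The second condition is equivalent to finiteness of the mean passage times. Under \eqref{eq: basic}, the \underline{time constant}
\[
\mu(x) = \lim_{n \to \infty} \frac{\E T(0,nx)}{n}, \qquad x \in \Z^d,
\]
exists and extends to a norm on $\mathbb{R}^d$; see \cite[Ch.~2]{ADH17}. We will also use the condition of van den Berg and Kesten \cite{BK93},
\begin{equation}\label{eq: useful}
F(r) < \vec{p}_c,
\end{equation}
in which $r$ is the bottom of the support of $t_e$ and $\vec{p}_c$ is the oriented bond percolation threshold.

Hammersley and Welsh conjectured that the mean time from $0$ to $n\mathbf{e}_1$ is nondecreasing in $n$, for paths confined to the strip between the two points. Van den Berg \cite{B83} gave a counterexample for small $n$. The question that remained (see \cite{ADH17,G14}) is whether
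\begin{equation}\label{eq: question}
\E T(0,(n+1)\mathbf{e}_1) \geq \E T(0,n\mathbf{e}_1) \quad \text{for all large } n.
\end{equation}
Bounds on the rate of convergence to $\mu$ do not answer it, because their error terms are much larger than one increment.

There are several partial results. Alm and Wierman \cite{AW99} proved monotonicity for certain restricted passage times in the plane. Howard \cite{H01} obtained it at large distances in Euclidean FPP, where the environment can be dilated, and Ahlberg \cite{A15a} did so for essentially one-dimensional graphs. For the unrestricted lattice model, Gou\'er\'e \cite{G14} proved monotonicity when $r>0$ and the weights lie in $[r,2r]$. For continuous weights in the plane, \eqref{eq: question} can also be deduced from the convergence and coalescence theorem of Damron and Hanson \cite{DH17}, provided the limit shape is differentiable. The recent preprint \cite{O26} supplies differentiability for Gamma weights. That route relies on planarity. As far as we know, for $d \geq 3$ the question has been open even for exponential weights.

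Our starting point is the work of Damron, Hanson, Janjigian, Lam, and Shen \cite{DHJLS} on the weights seen along a geodesic. They attach to an edge $e$ the largest value $D_e$ that its weight can take while $e$ remains in a geodesic. As $D_e$ is independent of $t_e$, this compares the numbers of light and heavy edges on the geodesic. They then bound $D_e$ using detours around $e$, and use a lattice animal inequality to control the places where their local estimates fail. We apply this scheme at many scales, with a threshold defined by the detours of size at most $m$. The comparison of light and heavy edges then measures the influence of the larger detours.

\subsection{Main results}

\subsubsection{Increments of the mean}

Our first result answers \eqref{eq: question} and identifies the limiting increment.

\begin{thm}\label{thm: main}
Let $d \geq 2$ and assume \eqref{eq: basic} and \eqref{eq: useful}. For every $x \in \Z^d$,
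\[
\lim_{n \to \infty} \big[ \E T(0,(n+1)x) - \E T(0,nx) \big] = \mu(x).
\]
In particular, if $x \neq 0$, then $\E T(0,nx)$ is strictly increasing for all large $n$.
\end{thm}

On the axis of the square lattice, condition \eqref{eq: useful} can be dropped.

\begin{thm}\label{thm: planar}
Let $d=2$, $\E t_e < \infty$, and $F(0)<1/2$. Then
\[
\lim_{n \to \infty} \big[ \E T(0,(n+1)\mathbf{e}_1) - \E T(0,n\mathbf{e}_1) \big] = \mu(\mathbf{e}_1) > 0.
\]
\end{thm}

For the proofs, we cut the environment along a hyperplane, move one side by $\pm x$, and fill the gap with new weights. The mean change in the passage time is exactly the increment we want. If we instead make a positive density of cuts and repair the old geodesic near each one, we find that a local repair costs at least $\pm\mu(x)$ on average. It therefore suffices to show that, after a single typical cut, the best path is a local repair of the old geodesic.

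\begin{rem}
We obtain no rate of convergence and make no claim about small $n$. The theorems do not cover $F(0) \geq p_c$, where $\mu$ vanishes, or the case $d \geq 3$ and $F(r) \geq \vec{p}_c$.
\end{rem}

\subsubsection{Long bypasses}

Since $F$ may have atoms, we need a rule for selecting a geodesic. Let $(U_e)$ be i.i.d.~uniform labels in $(0,1)$, independent of $t$. One path \underline{beats} another if its pair $(T(\pi), \sum_{e \in \pi} U_e)$ is lexicographically smaller. A self-avoiding path is \underline{optimal} if it beats all other self-avoiding paths with the same endpoints. Almost surely there is exactly one optimal path $\gamma = \gamma_n$ from $0$ to $nx$ (see Sec.~\ref{sec: known}). We denote its vertices by $v_0, \dots, v_{\#\gamma}$ and its edges by $e_i = \{v_{i-1},v_i\}$, and we write $\gamma[a,b]$ for its subpath from $v_a$ to $v_b$.

\begin{df}
For $a<b$, a path $\pi$ from $v_a$ to $v_b$ \underline{passes over} the indices in $(a,b]$ and has \underline{span} $b-a$. It is a \underline{$K$-bypass} if it shares at most $K$ edges with $\gamma[a,b]$ and $T(\pi) \leq T(\gamma[a,b]) + K$.
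\end{df}

\begin{thm}\label{thm: bypass}
Assume the hypotheses of Thm.~\ref{thm: main} with $x \neq 0$, or those of Thm.~\ref{thm: planar} with $x = \mathbf{e}_1$. For every $K \geq 1$,
\[
\lim_{R \to \infty} \limsup_{n \to \infty} \frac{1}{n} \E \#\{ i : \text{a $K$-bypass of span greater than $R$ passes over } i\} = 0.
\]
\end{thm}

Here is the idea. Consider the edges in a stretch of $\gamma$ whose weights could be raised without any detour of size at most $m$ taking over. If light and heavier weights occur among them in their natural proportions, then lowering a few weights hardly changes the law of the environment, and it destroys all long bypasses. This part follows the switching argument of Kesten's ratio limit theorem for self-avoiding walks \cite{K63}.

Suppose instead that light weights are in excess. Each raised weight then gains a fixed factor in probability, so some detour must take over within $C\log m$ raises. By exchanging weights along $\gamma$, we deduce that a fraction $c/\log m$ of its edges are first obstructed at a size between $m$ and about $m\log^5 m$. These fractions are not summable over disjoint ranges of sizes, so the excess cannot persist.

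\subsection{Outline of the paper}

Sec.~\ref{sec: bounds} states the known results we need and derives several estimates along $\gamma$. Thm.~\ref{thm: bypass} is proved in Sec.~\ref{sec: bypass}. In Sec.~\ref{sec: main} we carry out the cutting argument, which gives Thms.~\ref{thm: main} and \ref{thm: planar}. The vector $x \neq 0$ is fixed from now on. Unnumbered constants $c,C>0$ may change between lines, and depend only on $d$, $F$, and $x$ unless we say otherwise.

\section{Bounds along a geodesic}\label{sec: bounds}

\subsection{Weight levels and a supporting functional}

If $t_e$ is constant, then \eqref{eq: useful} fails and our planar statements are immediate, so we exclude this case. Choose $r < \beta_1 \leq \beta_3$ so that $[\beta_1,\beta_3]$ and $[\beta_3,\infty)$ both have positive probability. Let $\beta_2$ be a median of $t_e$ conditioned on $[\beta_1,\beta_3]$, and pick $\alpha \in (r,\beta_1)$. Writing $p(D) = \PP(t_e \in D)$, each of the sets
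\[
A = [0,\alpha], \quad B_1 = [\beta_1,\beta_2], \quad B_2 = [\beta_2,\beta_3], \quad B_3 = [\beta_3,\infty)
\]
has $p(D)>0$. An edge is \underline{heavy} if its weight is in $B_3$. Let $\tilde{T}$ and $\tilde\mu$ be the passage time and time constant for the weights $\tilde{t}_e = t_e + \one_{\{t_e \in B_3\}}$.

\begin{lem}\label{lem: h}
Under the hypotheses of Thm.~\ref{thm: bypass}, there is a linear functional $h$ on $\mathbb{R}^d$ such that $h(x) = \mu(x)$, $h \leq \mu$, and $h(z) < \tilde\mu(z)$ for all $z \neq 0$.
\end{lem}

\begin{proof}
Suppose first that \eqref{eq: useful} holds. We use the following result, which goes back to \cite{BK93} and in this generality is the one-edge case of Jacquet's pattern theorem \cite{J}. If the weights satisfy \eqref{eq: basic} and \eqref{eq: useful} and a Borel set $D$ has positive probability, then there is $c>0$ such that, with probability tending to one as $|z| \to \infty$, every geodesic from $0$ to $z$ has at least $c\|z\|_1$ edges with weight in $D$. Applied to $(\tilde t_e)$ and $D = [\beta_3+1,\infty)$, this gives $\mu(z) \leq \tilde\mu(z) - c\|z\|_1$. Any supporting functional of $\mu$ at $x$ will therefore do.

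In the remaining case $d=2$, $x=\mathbf{e}_1$, $\E t_e<\infty$, $r>0$, and $\vec{p}_c \leq F(r)<1$. Let $\mathcal{P}$ be the union of the four closed percolation cones about the diagonals. Marchand \cite{M02} showed that $\mu(z) = r\|z\|_1$ on $\mathcal{P}$. She also showed that for $z \notin \mathcal{P}$, the value $\mu(z)$ strictly increases when $F$ is replaced by a different, stochastically larger law with finite mean and the same $r$ and $F(r)$. Thus $\mu<\tilde\mu$ off $\mathcal{P}$. By \cite[Thm.~2.1]{AD13}, $\mu$ is differentiable at every nonzero point of $\mathcal{P}$, including boundary points, with gradient of the form $(\pm r,\pm r)$. Take $h(z) = \mu(\mathbf{e}_1)z_1$. Symmetry and convexity give $h \leq \mu$. Equality at a nonzero point of $\mathcal{P}$ would force the gradient there to be $(\mu(\mathbf{e}_1),0)$. So $h<\mu\leq\tilde\mu$ on $\mathcal{P} \setminus \{0\}$.
\end{proof}

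The rest of the paper uses only \eqref{eq: basic} and the conclusion of Lem.~\ref{lem: h}.

\subsection{Known estimates}\label{sec: known}

\begin{lem}\label{lem: known}
Under \eqref{eq: basic}, the following hold.
\begin{enumerate}
\item {\rm (\cite[Prop.~5.8]{K86})} There is $c_0>0$ such that, with probability at least $1-Ce^{-cj}$, every self-avoiding path from $0$ with $j$ edges has passage time at least $c_0j$.
\item {\rm (\cite{A15b})} For each $\delta>0$ there are $c,C>0$ such that $\PP(T(0,z) < \mu(z) - \delta \ell) \leq Ce^{-c\ell}$ whenever $\ell \geq \|z\|_1$.
\item {\rm (\cite[Prop.~2.1]{DHJLS})} For $\lambda \geq C$ and $y \neq 0$, the probability that some self-avoiding geodesic from $0$ to $y$ has at least $\lambda|y|$ edges is at most $\exp(-c(\lambda|y|)^{1/d})$.
\item {\rm (\cite[Prop.~A.1]{DHJLS})} Let $(X_e)$ be $k$-dependent Bernoulli$(p)$ variables, and let $\mathcal{N}_j$ be their largest sum over a connected set of $j$ edges touching $0$. Then $\E \mathcal{N}_j \leq Ck^dp^{1/d}j$.
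\end{enumerate}
\end{lem}

By item 1, almost surely only finitely many self-avoiding paths from a given vertex have passage time below a given level. Also, distinct finite edge sets have distinct label sums. Hence optimal paths exist and are unique. Their subpaths are optimal, and
\begin{equation}\label{eq: monotone}
\text{an optimal path stays optimal if we lower weights on it or raise weights off it.}
\end{equation}
Item 3 gives $\E\#\gamma \leq Cn$.

\begin{lem}\label{lem: animal}
For $u \in \Z^d$, let $E_u$ be an event of probability at most $p$, determined by the weights and labels within distance $k \geq 1$ of $u$. Then
\[
\E\#\{u \in \gamma : E_u \text{ occurs}\} \leq Ck^dp^{1/(2d)}n.
\]
\end{lem}

\begin{proof}
We may assume $0<p<1/2$. Let $X_e$ indicate that $E_u$ occurs at an endpoint of $e$. Increase these variables using independent coins so that all have mean $2p$. They are $Ck$-dependent, and the count in question is at most $2\mathcal{N}_{\#\gamma}$. Since $\mathcal{N}_j \leq j$, item 4 gives $\E \mathcal{N}_j^2 \leq Ck^dp^{1/d}j^2$. Now apply item 3 in the Cauchy--Schwarz bound
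\[
\E \mathcal{N}_{\#\gamma} \leq \sum_{i \geq 1} (\E \mathcal{N}_{in}^2)^{1/2}\, \PP(\#\gamma > (i-1)n)^{1/2}. \qedhere
\]
\end{proof}

\subsection{Weights near the geodesic}

The next lemma is a version for several edges of the threshold comparison in \cite[Sec.~3]{DHJLS}.

\begin{lem}\label{lem: harris}
Let $V$ be a finite set of vertices. Let $f \geq 0$ be a nondecreasing function of the weights of the edges contained in $V$. Then $\E f \one_{\{\gamma \text{ meets } V\}} \leq \E f \cdot \PP(\gamma \text{ meets } V)$.
\end{lem}

\begin{proof}
If $\gamma$ meets $V$, then it beats every path from $0$ to $nx$ that avoids $V$, and it still does when weights in $V$ are lowered. So $\{\gamma \text{ meets } V\}$ is decreasing in these weights. Condition on everything else and apply the Harris inequality.
\end{proof}

Put $\nu = \|x\|_\infty+1$ and $\Box_u = u+[-\nu-5,\nu+5]^d$. Let $\psi_u(t)$ be the largest passage time between two vertices of $u+[-\nu,\nu]^d$, when only paths in $\Box_u$ are allowed. Neighboring vertices are joined by $2d$ edge-disjoint paths with at most nine edges each. The least of their passage times exceeds $\lambda$ with probability at most $9^{2d}\PP(Y>\lambda/9)$. Therefore
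\begin{equation}\label{eq: psi}
\E\psi_0<\infty.
\end{equation}

Let $\rho(u)$ be the largest $j$ for which some self-avoiding path from $u$ with $j$ edges has passage time less than $c_0j$, or $0$ if there is no such $j$. Define
\[
w_i = 1+t_{e_i}+\rho(v_{i-1}) \quad \text{and} \quad W(a,b) = \sum_{a<i\leq b}w_i.
\]
By the definition of $\rho$, there is $C_K$ such that every self-avoiding path $\pi$ from $v_a$ satisfies
\begin{equation}\label{eq: reach}
T(\pi) \leq T(\gamma[a,b])+K \quad \Longrightarrow \quad \#\pi \leq C_K W(a,b).
\end{equation}

\begin{lem}\label{lem: w}
We have $\E\sum_i w_i \leq Cn$, and $\sup_n n^{-1}\E\sum_i w_i\one_{\{w_i>\lambda\}} \to 0$ as $\lambda \to \infty$.
\end{lem}

\begin{proof}
Since $\E\#\gamma \leq Cn$, it suffices to treat the terms $t_{e_i}$ and $\rho(v_{i-1})$ separately. Optimality gives $t_{e_i} \leq \psi_{v_i}$. By Lem.~\ref{lem: harris} with $V=\Box_u$,
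\[
\E\sum_{u \in \gamma}\psi_u\one_{\{\psi_u>\lambda\}} \leq \E\psi_0\one_{\{\psi_0>\lambda\}} \sum_u \PP(\gamma \text{ meets } \Box_u) \leq Cn\,\E\psi_0\one_{\{\psi_0>\lambda\}}.
\]
Next apply Lem.~\ref{lem: animal}, for each $j$, to the event that item 1 of Lem.~\ref{lem: known} fails at $u$. This yields
\[
\E\sum_{u \in \gamma}\rho(u)\one_{\{\rho(u)>\lambda\}} \leq Cn\sum_{j>\lambda}j^{d+1}e^{-cj}. \qedhere
\]
\end{proof}

For an integer $\ell \geq 1$, the \underline{runs} of $\gamma$ are its subpaths $\gamma[(j-1)\ell,j\ell]$ with $1 \leq j \leq \#\gamma/\ell$. Given $c_1>0$, a run with displacement $z$ is \underline{typical} if $h(z) \geq c_1\ell$ and it has at least $c_1\ell$ heavy edges.

\begin{lem}\label{lem: runs}
There is $c_1>0$ such that
\[
\lim_{\ell \to \infty}\limsup_{n \to \infty} \frac{\ell}{n}\E\#\{\text{atypical runs}\} = 0.
\]
\end{lem}

\begin{proof}
By Lem.~\ref{lem: h} and compactness, $\tilde\mu(z)-h(z) \geq c|z|$. Choose $c_1 \leq c_0/2$ so that $h(z) \geq c_0\ell/2$ implies $\tilde\mu(z)-h(z) \geq 3c_1\ell$. Fix $\delta \in (0,c_1)$. Call $u$ bad if some self-avoiding path $\sigma$ with $\ell$ edges, from $u$ to a point $u+z$, satisfies
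\[
T(\sigma)<c_0\ell, \quad T(\sigma)<\mu(z)-\delta\ell, \quad \text{or} \quad \tilde{T}(\sigma)<\tilde\mu(z)-\delta\ell.
\]
By items 1 and 2 of Lem.~\ref{lem: known}, this has probability exponentially small in $\ell$. By Lem.~\ref{lem: animal}, for large $\ell$ the expected number of bad vertices on $\gamma$ is at most $n/\ell^2$.

For a run $\sigma$ with displacement $z$, let $\xi = T(\sigma)-h(z)$. We always have $\xi \geq -C\ell$. Suppose that $\sigma$ does not start at a bad vertex, so that $\xi \geq -\delta\ell$. If $h(z)<c_0\ell/2$, then $\xi \geq c_1\ell$. If $h(z) \geq c_0\ell/2$ and $\sigma$ is atypical, then $\sigma$ has fewer than $c_1\ell$ heavy edges, and again
\[
\xi \geq \tilde\mu(z)-\delta\ell-c_1\ell-h(z) \geq c_1\ell.
\]
The sum of $\xi$ over all runs is at most $T(0,nx)-n\mu(x)+C\ell$. Consequently
\[
c_1\ell\, \E\#\{\text{atypical runs}\} \leq \E T(0,nx)-n\mu(x)+C\ell+C\delta n+Cn/\ell.
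\]
Divide by $n$ and let $n \to \infty$, $\ell \to \infty$, and $\delta \to 0$, in this order.
\end{proof}

\section{Proof of Thm.~\ref{thm: bypass}}\label{sec: bypass}

The argument has five steps. We use a tolerance $\eta \in (0,1)$, a constant $\Lambda = \Lambda(\eta)$ chosen in Step 3, and a large integer $m$. Set
\[
\ell = \lceil m\log^3m\rceil, \qquad L = \lceil m\log^5m\rceil, \qquad M = \lceil \Lambda\log m\rceil.
\]
In this section $o(1)$ refers to $m \to \infty$ with $\eta$ fixed, uniformly in $n$. In particular,
\begin{equation}\label{eq: scales}
mM^2/\ell = o(1) \quad \text{and} \quad M\ell/L = o(1).
\end{equation}

\medskip
\noindent
{\bf Step 1: Detours and free edges.}
Let $\sigma$ be any self-avoiding path, with vertices and edges indexed as for $\gamma$. A \underline{detour} of $\sigma$ over $(a,b]$ is a self-avoiding path $\pi$ that has the same endpoints as $\sigma[a,b]$ and shares no edge with $\sigma$. Its \underline{excess} is $T(\pi)-T(\sigma[a,b])$ and its \underline{size} is $\max\{b-a,\sqrt{\#\pi}\}$. Any competitor of $\sigma$ splits, at its visits to $\sigma$, into edges of $\sigma$ and (possibly reversed) detours. It follows that
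\begin{equation}\label{eq: detour}
\text{if $\sigma$ is not optimal, then some detour beats the subpath that it passes over.}
\end{equation}

\begin{df}
A detour over $(a,b]$ \underline{obstructs} an index $i \in (a,b]$ if it beats $\sigma[a,b]$ when $t_{e_i}$ is replaced by $\beta_3$. Let $S_\sigma(i)$ be the least size of such a detour, or $\infty$ if there is none. We call $i$ \underline{free} in $\sigma$ if $S_\sigma(i)>m$.
\end{df}

Freeness is a local form of the condition $D_{e_i} \geq \beta_3$. Among the weights on $\sigma$, it depends only on those $t_{e_j}$ with $0<|j-i|<m$. If $\sigma$ is optimal, then its heavy edges are free, by \eqref{eq: monotone}.

A \underline{block} is a self-avoiding path $\sigma$ with $5\ell$ edges. Divide its indices into consecutive intervals $Q_1,\dots,Q_5$ of length $\ell$. We use the same symbols for the five subpaths. For $Q \in \{Q_2,Q_4\}$, let $I_D(Q)$ be the set of indices in $Q$ that are free in $\sigma$ and have weight in $D$. Put
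\[
N_D(Q) = \#I_D(Q) \quad \text{and} \quad \chi(Q) = \frac{N_A(Q)/p(A)}{N_{B_1}(Q)/p(B_1)},
\]
with $\chi(Q)=\infty$ if the denominator is zero.

Call a list of indices \underline{separated} if any two entries differ by at least $m$. We will repeatedly use three facts.
\begin{itemize}
\item Changing $g$ weights on $\sigma$ changes each $N_D(Q)$ by at most $2mg$.
\item If we change the weights at a separated list of free indices, those indices remain free.
\item If at most $M$ indices are drawn independently and uniformly from a set of size at least $c\ell$, they are separated with probability $1-o(1)$, by \eqref{eq: scales}.
\end{itemize}

\medskip
\noindent
{\bf Step 2: A switching inequality.}
All of our modifications are of the following two kinds.

\begin{lem}\label{lem: switch}
Fix the labels, a self-avoiding path $\sigma$, an integer $g \geq 0$, and $\theta>0$. Let $f \geq 0$ be a measurable function of the weights.
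\begin{enumerate}
\item Let $I(t)$ and $I'(t)$ be measurable sets of indices of $\sigma$, with $t_{e_i} \in D$ for all $i \in I(t)$, and let $p(D')>0$. Draw $g$ indices independently and uniformly from $I(t)$. Obtain $t'$ by giving these edges independent new weights conditioned to lie in $D'$. Let $G$ be an event on which $I(t) \neq \emptyset$, the indices are distinct and belong to $I'(t')$, and $\#I'(t') \leq \theta\,\#I(t)$. Then
\[
\E f(t')\one_G \leq \left(\frac{\theta\, p(D)}{p(D')}\right)^g\E f(t).
\]
\item Let $I(t)$ and $I'(t)$ instead be sets of pairs of indices. Draw $g$ pairs independently and uniformly from $I(t)$, and obtain $t'$ by exchanging the two weights in each pair. Let $G$ be an event on which $I(t) \neq \emptyset$, the pairs are disjoint and belong to $I'(t')$, and $\#I'(t') \leq \theta\,\#I(t)$. Then $\E f(t')\one_G \leq \theta^g\,\E f(t)$.
\end{enumerate}
\end{lem}

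\begin{proof}
For a list $\mathbf{i}$ of $g$ distinct indices, obtain $t^{\mathbf{i}}$ by replacing the weights at $\mathbf{i}$ with unconditioned independent copies. The list is drawn with probability $(\#I(t))^{-g}$, which on $G$ is at most $\theta^g(\#I'(t'))^{-g}$. The conditioned weights have density at most $p(D')^{-g}$ relative to the unconditioned ones. So
\[
\E f(t')\one_G \leq \frac{\theta^g}{p(D')^g}\sum_{\mathbf{i}}\E\left[\one_{\{t_{e_i} \in D \text{ for all } i \in \mathbf{i}\}} \frac{\one_{\{\mathbf{i} \in I'(t^{\mathbf{i}})^g\}}}{(\#I'(t^{\mathbf{i}}))^g} f(t^{\mathbf{i}})\right],
\]
where $0/0=0$. The first indicator has mean $p(D)^g$ and is independent of $t^{\mathbf{i}}$, which has the law of $t$. After we replace $t^{\mathbf{i}}$ by $t$, the fractions sum to at most one. This proves item 1. Item 2 follows in the same way, without the first indicator and the density factor, since a fixed exchange preserves the law of $t$.
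\end{proof}

\medskip
\noindent
{\bf Step 3: Exceptional vertices.}
Call a self-avoiding path \underline{locally optimal} if it beats all other self-avoiding paths with the same endpoints and the same number of edges. This property is preserved by lowering weights on the path. For a block $\sigma$, let $O_\sigma$ be the event that $\sigma$ is a concatenation of at most five locally optimal paths. Each of these is determined by its length and endpoints. Hence, summing over the blocks that start at a given vertex,
\begin{equation}\label{eq: count}
\sum_\sigma \PP(O_\sigma) \leq \big[(5\ell+1)(10\ell+1)^d\big]^5.
\end{equation}

The \underline{raising experiment} in $Q$ draws $M$ indices independently and uniformly from $I_A(Q)$, and gives their edges independent new weights conditioned to lie in $B_1$. It \underline{succeeds} if the indices are separated and $O_\sigma$ occurs in the new weights. Set $c_2 = c_1\min\{p(A),p(B_2)\}/4$.

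\begin{df}\label{def: exceptional}
A vertex $u$ is \underline{exceptional} if, for some block $\sigma$ starting at $u$ and some $Q \in \{Q_2,Q_4\}$, one of the following holds.
\begin{enumerate}
\item The block is locally optimal, $N_{B_3}(Q) \geq c_1\ell$, and $N_D(Q)<c_2\ell$ for $D=A$ or $D=B_2$.
\item We have $N_A(Q) \geq c_2\ell$ and $\chi(Q)>1+\eta$, and the raising experiment in $Q$ succeeds with probability at least $1/2$, given the weights and labels.
\end{enumerate}
\end{df}

\begin{lem}\label{lem: exceptional}
There is $\Lambda = \Lambda(\eta)$ such that, for all large $m$ and all $n$, the expected number of exceptional vertices on $\gamma$ is at most $Cn/\ell^2$.
\end{lem}

\begin{proof}
Fix $\sigma$ and $Q$. For item 1, fix $D$ as well and apply Lem.~\ref{lem: switch}(1) with $g=M$, $I=I_{B_3}(Q)$, $I'=I_D(Q)$, and new weights in $D$. On the event in item 1, we may take $\theta=2c_2/c_1$ for large $m$, and then $\theta p(B_3)/p(D) \leq 1/2$. No weight increases, so $O_\sigma$ occurs afterward. The indices are separated with probability at least $1/2$. Thus the event in item 1 has probability at most $2\cdot2^{-M}\PP(O_\sigma)$.

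For item 2, apply Lem.~\ref{lem: switch}(1) to the raising experiment, with $I'=I_{B_1}(Q)$. On the event in item 2, we may choose $\theta$ so that
\[
\frac{\theta\,p(A)}{p(B_1)} = \frac{1}{1+\eta}+\frac{CmM}{\ell} \leq \frac{1}{1+\eta/2}.
\]
This event therefore has probability at most $2(1+\eta/2)^{-M}\PP(O_\sigma)$.

Now sum over $\sigma$ using \eqref{eq: count}. If $\Lambda$ is large enough, then $u$ is exceptional with probability at most $\ell^{-4d(d+1)}$ for large $m$. This event is determined within distance $10\ell+m^2 \leq \ell^2$ of $u$, so Lem.~\ref{lem: animal} gives the result.
\end{proof}

Group the runs of $\gamma$ by fives into blocks $\sigma_1,\sigma_2,\dots$, discarding any remainder. Events concerning $\sigma_j$ include the requirement that it exists. Call $\sigma_j$ \underline{regular} if its five runs are typical and its first vertex is not exceptional. Call it \underline{biased} if both $\chi(Q_2)$ and $\chi(Q_4)$ exceed $1+\eta$. Because heavy edges of $\sigma_j$ are free, a regular block satisfies
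\begin{equation}\label{eq: supply}
N_A(Q) \geq c_2\ell \quad \text{and} \quad N_{B_2}(Q) \geq c_2\ell \quad \text{for } Q = Q_2,Q_4.
\end{equation}

\medskip
\noindent
{\bf Step 4: Exchanging weights in a biased block.}
We bound the number of biased blocks in terms of
\[
\mathcal{D}_m = \E\#\{i : m<S_\gamma(i) \leq L\}.
\]

\begin{prop}\label{prop: biased}
For all large $m$ and all $n$,
\[
\E\#\{j : \sigma_j \text{ is regular and biased}\} \leq CM\left(\frac{\mathcal{D}_m}{\ell}+\frac{n}{L}\right).
\]
\end{prop}

\begin{proof}
Call a detour of $\gamma$ \underline{tight} if its excess is at most $\beta_3$. Define two events.
\begin{itemize}
\item $\mathcal{U}_j$: a tight detour with span at most $L$ and more than $L^2$ edges passes over an index of $\sigma_j$.
\item $\mathcal{V}_j$: for some $Q \in \{Q_1,Q_5\}$ that has at least $c_1\ell$ heavy edges, a tight detour with span greater than $L$ passes over an index of $\sigma_j$ but over no index of $Q$.
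\end{itemize}
Put
\[
\Phi_j = \frac{\#\{i \text{ in } \sigma_j : m<S_\gamma(i) \leq L\}}{c_2\ell}+\one_{\mathcal{U}_j}+\one_{\mathcal{V}_j}.
\]
We first claim that
\begin{equation}\label{eq: exchange}
\PP(\sigma_j \text{ is regular and biased}) \leq CM\,\E\Phi_j.
\end{equation}

Fix a self-avoiding path $\Gamma$ from $0$ to $nx$. Let $E$ be the event that $\gamma=\Gamma$, that $\sigma_j$ is regular and biased, and that
\begin{equation}\label{eq: direction}
N_{B_2}(Q_2)N_A(Q_4) \leq N_A(Q_2)N_{B_2}(Q_4).
\end{equation}
The case of the opposite inequality is treated by interchanging $Q_2$ with $Q_4$ and $Q_1$ with $Q_5$. On $E$, draw pairs $(i_1,i_1'),\dots,(i_M,i_M')$ independently and uniformly from $I = I_A(Q_2)\times I_{B_2}(Q_4)$. Let $t^{(g)}$ be the weights after the first $g$ exchanges. By \eqref{eq: supply}, the $2M$ indices are separated with probability at least $3/4$.

Suppose that they are separated and that $\Gamma$ is optimal in $t^{(M)}$. Run the raising experiment in $Q_2$, starting from $t$ and using the indices $i_1,\dots,i_M$. The resulting weights are at most $t^{(M)}$ on $Q_2$, because $\max B_1 \leq \min B_2$, and they are at least $t^{(M)}$ elsewhere. So the subpath $Q_2$ is optimal in them, by \eqref{eq: monotone}. The other four subpaths are optimal by comparison with $t$. Hence the experiment succeeds.

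By regularity and item 2 of Def.~\ref{def: exceptional}, success has probability less than $1/2$. Therefore, with conditional probability at least $1/4$, the indices are separated and for some $0 \leq g<M$,
\begin{equation}\label{eq: failure}
\Gamma \text{ is optimal in } t^{(g)} \text{ but not in } t^{(g+1)}.
\end{equation}

Consider such an outcome and write $i=i_{g+1}$. By \eqref{eq: detour}, a detour $\pi$ of $\Gamma$ beats some $\Gamma[a,b]$ in $t^{(g+1)}$ but not in $t^{(g)}$. An exchange preserves the sum of its two weights, so $i \in (a,b]$ and $i_{g+1}' \notin (a,b]$. In particular, $\pi$ passes over no index of $Q_5$. The new weight at $i$ is at most $\beta_3$. So in $t^{(g)}$, the detour $\pi$ is tight and obstructs $i$.

On the other hand, $i$ is still free in $\sigma_j$ for the weights $t^{(g)}$, by separation. Any detour of $\Gamma$ over $i$ with size at most $m$ is also a detour of $\sigma_j$, since $i \in Q_2$ and $m<\ell$. Hence $S_\Gamma(i)>m$ in $t^{(g)}$. If $\pi$ has size at most $L$, we obtain $m<S_\Gamma(i) \leq L$ in $t^{(g)}$. Otherwise $\mathcal{U}_j$ or $\mathcal{V}_j$ occurs in $t^{(g)}$; here we use that the weights on $Q_5$ have not changed.

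Let $G_g$ be the event that $E$ occurs and the indices in the first $g$ pairs are separated. Given these pairs, $i_{g+1}$ is uniform on a set of size at least $c_2\ell$. We have shown that
\begin{equation}\label{eq: sum_failure}
\frac14\PP(E) \leq \sum_{g=0}^{M-1}\E f(t^{(g)})\one_{G_g}, \quad \text{where } f = \one_{\{\gamma=\Gamma\}}\Phi_j.
\end{equation}
On $G_g$, the exchanged pairs belong to $I' = I_{B_2}(Q_2)\times I_A(Q_4)$ evaluated at $t^{(g)}$. By \eqref{eq: supply} and \eqref{eq: direction},
\[
\#I'(t^{(g)}) \leq \#I(t)+CmM\ell \leq (1+CmM/\ell)\,\#I(t).
\]
Since $(1+CmM/\ell)^M \leq 2$ for large $m$, Lem.~\ref{lem: switch}(2) bounds each term in \eqref{eq: sum_failure} by $2\E f(t)$. Summing over $\Gamma$ and the two cases in \eqref{eq: direction} proves \eqref{eq: exchange}.

It remains to show that $\sum_j(\PP(\mathcal{U}_j)+\PP(\mathcal{V}_j)) \leq Cn/L$. On $\mathcal{U}_j$, \eqref{eq: reach} shows that the sum of $w_i$ over the indices within $L$ of $\sigma_j$ is at least $cL^2$. Each index is counted for at most $CL$ blocks. Thus Lem.~\ref{lem: w} gives $\sum_j\PP(\mathcal{U}_j) \leq Cn/L$.

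For $\mathcal{V}_j$, let $\mathcal{C}$ be the set of indices passed over by a tight detour of span greater than $L$. Call a block \underline{split} if it has indices both in $\mathcal{C}$ and outside it. Each maximal interval of $\mathcal{C}$ has length greater than $L$, so at most $2\#\gamma/L$ blocks are split.

Fix an integer $q$ with $q(\beta_3-\alpha)>\beta_3$. Suppose that $\gamma=\Gamma$ and that $\mathcal{V}_j$ occurs with a specified $Q$. Draw $2q-1$ heavy edges of $Q$ independently and uniformly, and give them new weights in $A$. They are distinct with probability at least $1/2$. Afterward $\Gamma$ is still optimal, and the detour in the definition of $\mathcal{V}_j$ is still tight. Any detour of span greater than $L$ over the median lowered edge passes over at least $q$ lowered edges, so it is not tight. Hence $\sigma_j$ is split. Apply Lem.~\ref{lem: switch}(1) with $I'=Q$ and $\theta=1/c_1$, and sum over $\Gamma$ and $Q$. We get $\PP(\mathcal{V}_j) \leq C\,\PP(\sigma_j \text{ is split})$, and so $\sum_j\PP(\mathcal{V}_j) \leq Cn/L$.
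\end{proof}

\medskip
\noindent
{\bf Step 5: Lowering weights and choosing the scale.}
Fix $K \geq 1$ and $\varepsilon \in (0,1/4)$. Choose an integer $g$ with $(g-K)(\beta_1-\alpha)>K$, and take $\eta=\varepsilon/g$. Call $\sigma_j$ \underline{rigid} if no $K$-bypass passes over all of its indices. We claim that for large $m$,
\begin{equation}\label{eq: rigid}
\PP(\sigma_j \text{ is rigid}) \geq (1-4\varepsilon)\,\PP(\sigma_j \text{ is regular and not biased}).
\end{equation}

Fix $\Gamma$ again, and consider its $j$-th block. Let $\eta'$ be uniform on $[\eta,2\eta]$ and independent of everything else. Define $Q(t)=Q_2$ if $\chi(Q_2) \leq 1+\eta'$, and $Q(t)=Q_4$ otherwise. Suppose that $\gamma=\Gamma$ and that the block is regular and not biased. Then $\chi(Q(t)) \leq 1+2\eta$, so \eqref{eq: supply} gives $N_{B_1}(Q(t)) \geq c\ell$. Draw $g$ indices from $I(t)=I_{B_1}(Q(t))$, and obtain $t'$ by giving them new weights in $A$.

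If $Q(t)=Q_4$, this leaves $\chi(Q_2)$ unchanged. If $Q(t)=Q_2$, it changes $\chi(Q_2)$ by at most $Cmg/\ell$. As $\eta'$ is uniform, with conditional probability $1-o(1)$ we have $Q(t')=Q(t)$ and the indices are separated. On this event, Lem.~\ref{lem: switch}(1) applies, conditionally on $\eta'$, with $I'(t')=I_A(Q(t'))$ and $\theta p(B_1)/p(A) = 1+3\eta$.

Moreover, on this event $\Gamma$ is optimal in $t'$ and its $j$-th block is rigid. Indeed, suppose that a $K$-bypass $\pi$ of some $\Gamma[a,b]$ passes over the block in $t'$. After erasing loops, we may take $\pi$ self-avoiding. It was no faster than $\Gamma[a,b]$ in $t$, and it misses at least $g-K$ of the lowered edges. So in $t'$ it is slower by at least $(g-K)(\beta_1-\alpha)>K$, a contradiction. Summing the switching inequality over $\Gamma$ gives
\[
(1-o(1))\,\PP(\sigma_j \text{ is regular and not biased}) \leq (1+3\eta)^g\,\PP(\sigma_j \text{ is rigid}).
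\]
This proves \eqref{eq: rigid}, since $(1+3\eta)^{-g} \geq 1-3\varepsilon$.

Now suppose that a $K$-bypass of span greater than $10\ell$ passes over an index $i$. Then $i$ is within $5\ell$ of a block that the bypass passes over entirely. Let $\mathcal{B}(R)$ denote the expected number of indices in the statement of Thm.~\ref{thm: bypass}. From \eqref{eq: rigid}, Lem.~\ref{lem: exceptional}, and Prop.~\ref{prop: biased},
\begin{align}
\mathcal{B}(10\ell) &\leq 15\ell\,\E\#\{j : \sigma_j \text{ is not rigid}\} \nonumber \\
&\leq C\left(\varepsilon n+\ell\,\E\#\{\text{atypical runs}\}+\frac{n}{\ell}+\frac{M\ell}{L}n+M\mathcal{D}_m\right). \label{eq: total}
\end{align}
Here $C$ does not depend on $\varepsilon$. By Lem.~\ref{lem: runs} and \eqref{eq: scales}, there is $m_1$ such that for each $m \geq m_1$, the three middle terms sum to at most $\varepsilon n$ for all large $n$.

To handle the last term, put $m_{k+1}=L(m_k)$. The intervals $(m_k,m_{k+1}]$ are disjoint, and $S_\gamma(i)$ does not depend on $m$. Therefore
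\begin{equation}\label{eq: budget}
\sum_k\mathcal{D}_{m_k} \leq \E\#\gamma \leq Cn.
\end{equation}
The numbers $\lambda_k=\log m_k$ tend to infinity and satisfy $\lambda_{k+1}-\lambda_k \leq 6\log\lambda_k$, so
\[
\sum_k\frac{1}{\lambda_k} \geq \sum_k\frac{\lambda_{k+1}-\lambda_k}{6\lambda_k\log\lambda_k} \geq \int_{\lambda_1}^\infty\frac{\mathrm{d}\lambda}{6\lambda\log\lambda} = \infty.
\]
We can thus choose $k_1$, independently of $n$, with $\sum_{k \leq k_1}1/M(m_k) \geq 1/\varepsilon$. By \eqref{eq: budget}, for every $n$ there is $k \leq k_1$ such that $M(m_k)\mathcal{D}_{m_k} \leq C\varepsilon n$. Use this scale in \eqref{eq: total}. Only finitely many scales are involved, so we obtain $\mathcal{B}(R) \leq C\varepsilon n$ for $R \geq 10\ell(m_{k_1})$ and all large $n$. As $\varepsilon$ was arbitrary, Thm.~\ref{thm: bypass} follows. \qed

\section{Proofs of Thms.~\ref{thm: main} and \ref{thm: planar}}\label{sec: main}

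Write $\tau(n)=\E T(0,nx)$. We will show that, for each $s \in \{1,-1\}$,
\begin{equation}\label{eq: goal}
\liminf_{n \to \infty}\,[\tau(n+s)-\tau(n)] \geq s\mu(x).
\end{equation}
The case $s=1$ bounds the increments below and the case $s=-1$ bounds them above, so this proves both theorems. Fix $s$, and put $y=nx$ and $y'=(n+s)x$.

\medskip
\noindent
{\bf Step 1: A single cut.}
For $k \in \Z$, let
\[
H_k^- = \{z \in \Z^d : h(z)<k-\mu(x)\} \quad \text{and} \quad H_k^+ = \{z \in \Z^d : h(z) \geq k\}.
\]
The sets $H_k^-$ and $H_k^++sx$ are disjoint. Define weights $t^k$ by $t_e^k=t_e$ for $e \subset H_k^-$ and $t^k_{e+sx}=t_e$ for $e \subset H_k^+$. The remaining edges are called \underline{new}. They receive independent weights with distribution $F$, independently for different $k$. An edge of the original configuration is \underline{cut} if it is contained in neither $H_k^-$ nor $H_k^+$.

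The weights $t^k$ have the law of $t$. Let $T^k$ be their passage time, and let $\gamma^k$ be their optimal path from $0$ to $y'$, defined with independent labels. Choose a constant $C_1$ so that the zone
\[
Z_k = \{z : |h(z)-k| \leq C_1\}
\]
contains $\Box_u$ for every endpoint $u$ of a cut or new edge.

Let $\phi(z)=z+sx$ for $z \in H_k^+$, and $\phi(z)=z$ otherwise. We \underline{push forward} a path by replacing each uncut edge with its copy, and each cut edge $\{u,v\}$ with a \underline{patch}. This is a path in $\Box_u$ from $\phi(u)$ to $\phi(v)$ whose $T^k$-time is at most $\psi_u(t^k)$. In the same way, we \underline{pull back} a path from $t^k$ to $t$. For this we subtract $sx$ from the vertices in $H_k^++sx$, leave the others fixed, and patch the new edges. Set
\[
n_k = \#(\gamma \cap Z_k), \quad X_k = \sum_{u \in \gamma \cap Z_k}\psi_u(t^k), \quad X_k' = \sum_{u \in \gamma^k \cap Z_k}\psi_u(t), \quad V_k = n_k+X_k+X_k',
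\]
where the intersections are sets of vertices.

\begin{lem}\label{lem: ui}
We have $\displaystyle \lim_{K \to \infty}\limsup_{n \to \infty}\frac1n\sum_{k \in \Z}\E V_k\one_{\{V_k>K\}}=0$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq: visits}
\lim_{K \to \infty}\limsup_{n \to \infty}\frac1n\sum_k\E(n_k-K)_+=0.
\end{equation}
Divide $\gamma$ into runs of length $\ell$. Call the $j$-th run lagging if, for some run $j' \geq j$,
\[
h(v_{j'\ell})-h(v_{(j-1)\ell})<(j'-j+1)c_1\ell/2.
\]
A typical run increases $h$ by at least $c_1\ell$, and no run decreases it by more than $C\ell$. So a fraction at least $c$ of the runs $j,\dots,j'$ are atypical. Working from left to right, we can cover the lagging runs by disjoint intervals of this kind. Hence there are at most $C\#\{\text{atypical runs}\}$ lagging runs.

If runs $j \leq j'$ both meet $Z_k$ and run $j$ is not lagging, then $j'-j \leq C$. So all but $C\ell$ vertices of $\gamma \cap Z_k$ belong to lagging runs. Each vertex lies in at most $C$ zones. Therefore
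\[
\sum_k(n_k-C\ell)_+ \leq C\ell\,\#\{\text{atypical runs}\},
\]
and \eqref{eq: visits} follows from Lem.~\ref{lem: runs}. Each $\gamma^k$ has the law of $\gamma_{n+s}$, so \eqref{eq: visits} also holds for $n_k'=\#(\gamma^k \cap Z_k)$.

Next, condition on the weights of the new edges. Then $\psi_u(t^k)$ is a nondecreasing function of the original weights within distance $C$ of $u$. Applying Lem.~\ref{lem: harris} and averaging over the new weights, we get
\[
\sum_k\E(X_k-\lambda n_k)_+ \leq \sum_k\sum_{u \in Z_k}\E\psi_u(t^k)\one_{\{\psi_u(t^k)>\lambda,\ u \in \gamma\}} \leq Cn\,\E\psi_0\one_{\{\psi_0>\lambda\}}.
\]
The same bound holds for $X_k'$ and $n_k'$, because $t$ is obtained from $t^k$ by copying and by adding independent weights on the cut edges. Choose $\lambda$ large using \eqref{eq: psi}, and then use \eqref{eq: visits}. This shows that \eqref{eq: visits} holds with $V_k$ in place of $n_k$. Finally, $V_k\one_{\{V_k>K\}} \leq 2(V_k-K/2)_+$.
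\end{proof}

\medskip
\noindent
{\bf Step 2: The mean cost of a local repair.}
Let $R \geq C_1+2\mu(x)$ be an integer. We use the cuts with index in
\[
\mathcal{K} = \{k \in \Z : 3R \leq k \leq n\mu(x)-3R\}.
\]
For these, $0 \in H_k^-$ and $y \in H_k^+$. The variable $\Delta_k = T^k(0,y')-T(0,y)$ satisfies
\begin{equation}\label{eq: exact}
\E\Delta_k = \tau(n+s)-\tau(n).
\end{equation}
Consider the slabs
\[
\Sigma_k = \{z : k-R \leq h(z) \leq k+R\} \quad \text{and} \quad \Sigma_k' = \{z : k-R \leq h(z) \leq k+R+s\mu(x)\}.
\]
Both contain $Z_k$, and $\phi(\Sigma_k) \subset \Sigma_k'$. A \underline{piece} is a maximal subpath of $\gamma$ in $\Sigma_k$. Define
\[
\Delta_k^{\mathrm{loc}} = \sum_{\text{pieces } \gamma[a,b]}\Big[T^k_{\Sigma_k'}(\phi(v_a),\phi(v_b))-T(\gamma[a,b])\Big],
\]
where the subscript restricts paths to $\Sigma_k'$. The edges of $\gamma$ outside the pieces are uncut. So replacing each piece by a path in $\Sigma_k'$ and copying the other edges gives a path from $0$ to $y'$. One such path is the push-forward of $\gamma$. Pulling back $\gamma^k$ gives a bound in the other direction. Altogether,
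\begin{equation}\label{eq: sandwich}
-X_k' \leq \Delta_k \leq \Delta_k^{\mathrm{loc}} \leq X_k.
\end{equation}

\begin{lem}\label{lem: many}
For fixed $R$, we have $\sum_{k \in \mathcal{K}}\E\Delta_k^{\mathrm{loc}} \geq s\mu(x)\#\mathcal{K}-o(n)$ as $n \to \infty$.
\end{lem}

\begin{proof}
Let $k_1<\dots<k_J$ be the elements of $\mathcal{K}$ in one residue class modulo $3R$, and put $k_0=-\infty$ and $k_{J+1}=\infty$. Then $J \leq n/2$ for large $n$. We make all $J$ cuts at once. For $0 \leq j \leq J$, set
\[
t^*_{e+jsx}=t_e \quad \text{if } e \subset \{z : k_j \leq h(z)<k_{j+1}-\mu(x)\}.
\]
The translated regions are disjoint. Every remaining edge is the translate by $(j-1)sx$ of a new edge of $t^{k_j}$, for exactly one $j$, and we give it the weight of that new edge.

The weights $t^*$ are i.i.d.~with distribution $F$. On $\Sigma_{k_j}'+(j-1)sx$ they are a translate of $t^{k_j}$. The slabs $\Sigma_{k_j}$ are disjoint, so we can repair the pieces in all of them and copy the other edges of $\gamma$. This gives
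\[
T^*(0,(n+sJ)x) \leq T(0,y)+\sum_{j=1}^J\Delta_{k_j}^{\mathrm{loc}}.
\]
Take expectations. By the definition of $\mu$, we have $\tau(n+sJ)-\tau(n)=sJ\mu(x)+o(n)$. Summing over the $3R$ residue classes proves the lemma.
\end{proof}

\medskip
\noindent
{\bf Step 3: Local repairs are usually optimal.}
Fix $K \geq 1$. Consider a $K$-bypass over $(a,b]$. By \eqref{eq: reach} and loop erasure, all its vertices are within distance $C_KW(a,b)$ of $v_a$, as are those of $\gamma[a,b]$. We may therefore choose $C_2=C_2(K)$ such that
\begin{equation}\label{eq: near}
\text{if either path meets } Z_k, \text{ then } |h(z)-k| \leq C_2W(a,b) \text{ for all } z \text{ on both paths.}
\end{equation}
Given $R_0>0$, call $k$ \underline{spoiled} if there is a $K$-bypass over some $(a,b]$ with $W(a,b)>R_0$ and $|h(v_a)-k| \leq C_2W(a,b)$.

\begin{lem}\label{lem: spoiled}
For fixed $K$, we have $\displaystyle \lim_{R_0 \to \infty}\limsup_{n \to \infty}\frac1n\E\#\{k : k \text{ is spoiled}\}=0$.
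\end{lem}

\begin{proof}
Let $\mathcal{W}$ be the set of indices passed over by $K$-bypasses with $W(a,b)>R_0$. For any $R_1 \geq 1$, such a bypass either has span greater than $R_1$ or passes over an index with $w_i>R_0/R_1$. Hence
\[
\E\#\mathcal{W} \leq \mathcal{B}(R_1)+2R_1\E\#\{i : w_i>R_0/R_1\}.
\]
By Thm.~\ref{thm: bypass} and Lem.~\ref{lem: w}, $\limsup_n n^{-1}\E\#\mathcal{W}$ tends to zero as $R_0 \to \infty$. By Lem.~\ref{lem: w} again, so does $\limsup_n n^{-1}\E\sum_{i \in \mathcal{W}}w_i$.

Let $(a,b]$ be a maximal interval of $\mathcal{W}$. Bypasses over its subintervals can spoil only those $k$ within $(C+C_2)W(a,b)$ of $h(v_a)$. So the number of spoiled $k$ is at most a $K$-dependent constant times $\sum_{i \in \mathcal{W}}w_i$.
\end{proof}

\begin{lem}\label{lem: equal}
Let $R \geq C_2R_0+C_1+2\mu(x)$. If $k \in \mathcal{K}$ is not spoiled and $V_k \leq K$, then $\Delta_k=\Delta_k^{\mathrm{loc}}$.
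\end{lem}

\begin{proof}
Call the vertices $\phi(v_i)$ with $v_i \in H_k^- \cup H_k^+$ marked. They are distinct and include $0$ and $y'$. Put $a_0=0$. From $\phi(v_{a_{j-1}})$, follow $\gamma^k$ until it first meets a marked vertex $\phi(v_i)$ with $i>a_{j-1}$, and set $a_j=i$. This divides $\gamma^k$ into paths $\pi_j$. Their pull-backs $\hat\pi_j$ go from $v_{a_{j-1}}$ to $v_{a_j}$.

We claim that each $\hat\pi_j$ is a $K$-bypass. By \eqref{eq: sandwich},
\[
\sum_j\big[T(\hat\pi_j)-T(\gamma[a_{j-1},a_j])\big] \leq \Delta_k+X_k' \leq K.
\]
Every term is nonnegative, so every term is at most $K$. If $a_j-a_{j-1}=1$, then at most one edge is shared with $\gamma[a_{j-1},a_j]$. Otherwise, each edge of that subpath has an endpoint $v_i$ with $a_{j-1}<i<a_j$. By the choice of $a_j$, the path $\pi_j$ contains no copy of such an edge. All shared edges thus belong to patches and lie in $Z_k$. There are at most $n_k \leq K$ of them, which proves the claim.

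Suppose that neither $\hat\pi_j$ nor $\gamma[a_{j-1},a_j]$ meets $Z_k$. Then no cut or new edges are involved, and
\[
T^k(\pi_j)=T(\hat\pi_j) \geq T(\gamma[a_{j-1},a_j]).
\]
In this case replace $\pi_j$ by the copy of $\gamma[a_{j-1},a_j]$, which does not increase the $T^k$-time.

For every other $j$, \eqref{eq: near} applies. Because $k$ is not spoiled, $W(a_{j-1},a_j) \leq R_0$. Pulling back changes the value of $h$ at a vertex by at most $\mu(x)$. By \eqref{eq: near} and the choice of $R$, it follows that $\gamma[a_{j-1},a_j]$ lies in a single piece and that $\pi_j$ lies in $\Sigma_k'$.

We have produced a path from $0$ to $y'$ with $T^k$-time at most $T^k(0,y')$. It is obtained from $\gamma$ by replacing each piece with a path in $\Sigma_k'$ and copying the remaining edges. Thus $\Delta_k^{\mathrm{loc}} \leq \Delta_k$, and \eqref{eq: sandwich} gives equality.
\end{proof}

\medskip
\noindent
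{\bf Step 4: Conclusion.}
Let $\varepsilon>0$. Choose $K$ by Lem.~\ref{lem: ui} and then $R_0$ by Lem.~\ref{lem: spoiled}, so that for all large $n$,
\[
\sum_k\E V_k\one_{\{V_k>K\}} \leq \varepsilon n \quad \text{and} \quad K\,\E\#\{k : k \text{ is spoiled}\} \leq \varepsilon n.
\]
Fix $R$ as in Lem.~\ref{lem: equal}. That lemma and \eqref{eq: sandwich} show that for $k \in \mathcal{K}$,
\[
\Delta_k^{\mathrm{loc}}-\Delta_k \leq V_k\one_{\{V_k>K\}}+K\one_{\{k \text{ is spoiled}\}}.
\]
Sum over $k \in \mathcal{K}$ and use \eqref{eq: exact} and Lem.~\ref{lem: many} to get
\[
[\tau(n+s)-\tau(n)]\,\#\mathcal{K} \geq s\mu(x)\#\mathcal{K}-2\varepsilon n-o(n).
\]
Since $\#\mathcal{K}/n \to \mu(x)>0$ and $\varepsilon$ is arbitrary, this proves \eqref{eq: goal}, and with it Thms.~\ref{thm: main} and \ref{thm: planar}. \qed

\end{document}
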